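\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teor}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{schol}[lemma]{Scholium}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\QZ}{\mathbf Q_\ell/\mathbf Z_\ell}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\lk}{\mathrm{lk}}

\title{$\cH$-cohomology and non-divisible higher cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\parbox{3.4in}{\small {\it Contents}\\ 0.\,Introduction 1.\,Preliminaries
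2.\,Linking numbers 3.\,Hypergeometric classes 4.\,The range of divisibility
5.\,Products of K3 surfaces\\ {\it Appendix}\, A.\,Comments\\ {\it References}}
\end{center}

\setcounter{section}{-1}
\section{Introduction}

The sheaves $\cH^q$ of Bloch and Ogus \cite{BO} tie the cohomology of a smooth
variety to its cycles. Barbieri-Viale \cite{BV} developed their cohomology in
parallel with $\cK$-cohomology, proved the birational invariance of the groups
$H^0(X,\cH^q)$, and proposed them as a tool for the study of cycles. Here these
groups are used to settle a question on the structure of higher $K$-groups.

Let $X$ be smooth and projective over an algebraically closed field $k$, and let
$\ell$ be a prime invertible in $k$. The group $K_1(k)=k^*$ is divisible, and the
known results suggest that, apart from the Chow groups, all of motivic cohomology
is divisible up to torsion:
\begin{equation}\label{star}
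H^i_M(X,\Z(n))\otimes\QZ=0\qquad (i\neq 2n).
\end{equation}
In weight two this goes back to Colliot-Th\'el\`ene and Raskind \cite{CTR}. It
holds for $i\leq n+1$ and for $n\geq\dim X$. Colliot-Th\'el\`ene and Schreieder
recently proved the corresponding vanishing for every step of the coniveau
filtration except the last, and asked whether (\ref{star}) is always true
\cite[Question 1.7]{CTS}.

We show that the answer is negative in every case left open by the two ranges
above. Over any algebraically closed field which is not algebraic over a finite
field, (\ref{star}) fails for some $X$ of dimension $d$ if and only if
$$n+2\leq i<2n\quad\mbox{and}\quad n<d.$$
Likewise, for $m\geq1$, the group $K_m(X)\otimes\QZ$ is non-zero for some $X$ of
dimension $d$ if and only if $d\geq m+3$ (Theorem~\ref{range}). The restriction
on the field is to be expected, since over $\overline\F_p$ Parshin's conjecture
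implies (\ref{star}).

Over $\C$ much more is true. For every $m\geq1$ there is a smooth projective
variety of dimension $m+3$ with
$$K_m(X)\cong\Z\oplus K',\qquad CH^{m+2}(X,m)\cong\Z\oplus M'$$
for some groups $K'$ and $M'$ (Theorem~\ref{hyper}). If $X$ is the product of two
very general members of an explicit pencil of K3 surfaces, then $K_1(X)$ and
$$H^2(X,\cK_3)=CH^3(X,1)$$
have free direct summands of infinite rank (Theorem~\ref{k3}). In particular
$CH^3(X,1)/\ell$ is infinite for all $\ell$. Alexandrou and Zhou \cite{AZ}, who
obtained infinitely many torsion classes modulo $\ell$ in dimension $m+4$, note
that no $(m+3)$-fold with $CH^{m+2}(X,m)/\ell$ infinite for all $\ell$ was known
for any $m\geq1$. Theorem~\ref{k3} supplies one for $m=1$.

The homomorphisms to $\Z$ are linking numbers. A higher cycle of weight $d-1$ and
degree $d+1$ on a $d$-fold is the boundary of a class in $H^0(X,\cH^d)$. The
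vanishing tori of a maximal degeneration can be moved off any given divisor, so
this class can be evaluated on them. A combination of such tori which is
homologous to zero in $X$ then gives a well defined integer.

Several ideas come from earlier work. Proving non-divisibility of ordinary cycles
from an Abel--Jacobi class and a bound on coniveau is the method of Bloch and
Esnault \cite{BE}, Schoen \cite{Sc} and Totaro \cite{To}; their bound comes from
$p$-adic Hodge theory. Detecting unramified classes by residues at a total
degeneration goes back to Gabber \cite[Appendix]{CT}. The cycles of \S3 are
Hadamard products in the spirit of Golyshev and Kerr \cite{GK}. Those of \S5 are
close relatives of the cycles attached to higher Green's functions
\cite{Me,Sr,DK}, and the use of isogenies to get infinitely many is due to Nori
\cite{No}.

Section 2 constructs the linking numbers, in Betti and in $\ell$-adic cohomology.
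Sections 3 and 5 provide the cycles, and Section 4 deduces the exact range of
(\ref{star}). The Appendix says what remains open.

\section{Preliminaries}

\subsection{Motivic cohomology}

For smooth $X$ we write $H^i_M(X,\Z(n))=CH^n(X,2n-i)$ \cite{Bl}. We use the
localization sequences, and the cycle maps with supports to Betti and continuous
$\ell$-adic cohomology. These maps commute with localization, products and proper
push-forward. For a field $F$ one has
\begin{equation}\label{field}
H^i_M(F,\Z(n))=0\qquad(i>n).
\end{equation}
Let $X$ be smooth and projective over an algebraically closed field. The
following facts are known.
\begin{description}
\item[M1] If $i\neq2n$, the image of $H^i_M(X,\Z(n))$ in $H^i(X,\Z_\ell(n))$ is
torsion. Indeed each class is fixed by the Galois group of a finitely generated
field, while the weight $i-2n$ is not zero. By comparison, the same holds in
Betti cohomology.
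\item[M2] The map $H^i_M(X,\QZ(n))\to H^i_{\acute et}(X,\QZ(n))$ is injective if
$i\leq n+1$ \cite{GL,Vo} or $n\geq\dim X$ \cite{Su}.
\item[M3] For $m\geq1$ the Chern class $K_m(X)\to CH^n(X,m)$ is a homomorphism,
surjective after tensoring with $\Q$ \cite{Bl,Le}.
\item[M4] After localization at $\ell$, the group $K_m(X)$ has a finite
filtration with quotients $Z_n/B_n$, where $B_n\subset Z_n\subset CH^n(X,m)$ and
both $B_n$ and $CH^n(X,m)/Z_n$ have finite exponent. This follows from the motivic
spectral sequence and its Adams operations \cite{FS,GS}.
\end{description}

An abelian group $M$ satisfies $M\otimes\QZ=0$ if and only if
$M=\ell^\nu M+M_{\rm tors}$ for all $\nu$. Such a group has no non-zero
homomorphism to $\Z_\ell$. The property passes to quotients, to extensions, and
to subgroups with quotient of finite exponent.

\begin{lemma}\label{change}
Let $k_0\subset k$ be algebraically closed fields and $X$ smooth over $k_0$. Put
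$M(k)=H^i_M(X_k,\Z(n))$.
\begin{enumerate}
\item[(i)] The map $M(k_0)\otimes\QZ\to M(k)\otimes\QZ$ is injective, and
likewise for $K_m$.
\item[(ii)] In characteristic zero, $M(k_0)/{\rm tors}\to M(k)/{\rm tors}$ has a
retraction.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The field $k$ is a filtered union of smooth $k_0$-algebras, each with a
$k_0$-point. So the map is a filtered colimit of split injections.

(ii) By transfinite induction we may assume $k=\overline{k_0(s)}$. Embed $k$ in
the field of Puiseux series in $s$. A finite extension $L$ of $k_0(s)$ in $k$
then has a distinguished place, of ramification index $e$, and a uniformizer
$\varpi$ with leading term $s^{1/e}$. Put $sp_L(a)=\partial(\{\varpi\}\cdot a)$.
This is the identity on classes coming from $k_0$. Since $s/\varpi^e$ is a unit
with value $1$, we have $e\,sp_L(a)=\partial(\{s\}\cdot a)$. Under a field
extension residues are multiplied by the ramification index. Hence the maps
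$sp_L$ are compatible modulo torsion.
\end{proof}

\subsection{Two settings}\label{settings}

We treat two situations together. In both, a bar denotes base change to
$\overline K$.

{\it \'Etale setting.} $K$ is a field with a discrete valuation $v$, and $\ell$
is invertible in the residue field. We put $A=\Z_\ell$, and
$G_L={\rm Aut}(\overline K/L)$ for $L$ finite over $K$.

{\it Betti setting.} $k_1\subset\C$ is countable and algebraically closed, $B$ is
a smooth projective curve over $k_1$, and $v\in B(k_1)$. A point $b$ of
$B^*=B(\C)-B(k_1)$ embeds $K=k_1(B)$ in $\C$, and $\overline K$ is its algebraic
closure in $\C$. We put $A=\Z$ and $G_K=\pi_1(B^*,b)$. A finite extension
$L\subset\overline K$ corresponds to a pointed curve $B'$ over $B$, and
$G_L=\pi_1(B'^*)$ has finite index in $G_K$. A variety over $L$ spreads out to a
family which is topologically locally trivial over a Zariski open set defined
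over $k_1$. Such an open set contains $B'^*$, so $G_L$ acts on the cohomology of
the variety. A loop can be moved off a countable set, so $G_L$ surjects onto the
fundamental group of each such open set.

In both settings $N$ is the logarithm of the unipotent part of the local
monodromy at $v$. We trivialize Tate twists over $\overline K$, keeping the
twisted action of $G_L$.

Let $Y$ be smooth over $L$, and let $\xi\in H^{d+1}_M(Y,\Z(n))$ have torsion class
in $H^{d+1}(\overline Y,A)$. The Hochschild--Serre spectral sequence, or the Leray
spectral sequence of a spread, gives
$$c(\xi)\in H^1(G_L,H^d(\overline Y,A(n))_\Q).$$
This class commutes with pull-back and proper push-forward. Restriction to
subgroups of finite index is injective, so we regard $c(\xi)$ in the direct limit
over $L$.

We use the following standard description (cf.\ \cite[\S9]{Ja}). Suppose that
$\xi$ comes from a class $\xi_Z$ with support in a closed set $Z$, and that
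$\alpha\in H^d(\overline Y-\overline Z,A)_\Q$ has as boundary the cycle class of
$\xi_Z$. Then
\begin{equation}\label{cocycle}
g\longmapsto g\alpha-\alpha
\end{equation}
takes values in the image $I$ of $H^d(\overline Y,A)_\Q$, and represents the image
of $\pm c(\xi)$ in $H^1(G_L,I)$.

\subsection{Hypergeometric sheaves}\label{katz}

Let $h$ be invertible in an algebraically closed field, and write $\cL_\alpha$ for
the Kummer sheaf of a character $\alpha$ of $\mu_h$. Put $U=\Gm-\{1\}$. Let
$\alpha_0,\dots,\alpha_r,\beta$ be characters with $\alpha_j\neq\beta$ for all $j$.
Let $\cK_j$ be the extension by zero from $U$ to $\Gm$ of
$$\cL_{\alpha_j}(x)\otimes\cL_{\beta/\alpha_j}(1-x),$$
and let $p:\Gm^{r+1}\to\Gm$ be the product map. Katz's theorem
\cite[8.4.2 and \S8.17]{Ka} states that
$$Rp_!(\cK_0\boxtimes\dots\boxtimes\cK_r)=\cV[-r],$$
where $\cV$ is the direct image of an irreducible, tame, lisse $\Ql$-sheaf of rank
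$r+1$ on $U$, whose local monodromy at $\infty$ is a single Jordan block.

In characteristic zero this follows by spreading out, and $\cV$ is lisse on $U$
over $\Z[\mu_h,1/D]$ for some $D$. By Verdier duality the same statements hold for
$Rp_*$, whose formation commutes with passage to the fibres over $U$.

\section{Linking numbers}

Work in either setting of \S\ref{settings}. Let $X$ be smooth, projective and
geometrically connected over $K$, of dimension $d\geq4$, and put
$$M(X)=H^{d+1}_M(\overline X,\Z(d-1))=CH^{d-1}(\overline X,d-3).$$
Since $d+1\neq2(d-1)$, the map $c$ is defined on all of $M(X)$, by M1.

\begin{teor}[Linking]\label{link}
Let $V$ be an irreducible $\Ql$-representation of $G_K$ on which $N^d\neq0$, and
let $\pi:H^d(\overline X,\Ql(d-1))\to V$ be equivariant. There is a family of
homomorphisms $\lk_r:M(X)\to A$ whose common kernel is contained in the kernel of
$$\pi c:M(X)\to\varinjlim_L H^1(G_L,V).$$
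In the Betti setting, $M(X)$ has a free direct summand whose rank is at least the
dimension of the span of $\pi c(M(X))$.
\end{teor}

\subsection{The unramified class of a higher cycle}

Let $F$ be the function field of $\overline X$. Write $H^d(F,A)$ for the direct
limit of the groups $H^d(X',A)$ over the non-empty open sets
$X'\subset\overline X$. Those defined over $K$ are cofinal, so $G_K$ acts on this
limit.

By (\ref{field}), both $H^d_M(F,\Z(d-1))$ and $H^{d+1}_M(F,\Z(d-1))$ vanish. Hence
$$\varinjlim_Z H^{d+1}_{M,Z}(\overline X,\Z(d-1))\ \cong\ M(X),$$
where $Z$ runs over the proper closed subsets. Thus every $\xi\in M(X)$ has a
{\em canonical} lift $\xi_Z$ with supports. We also have the exact sequence
$$H^d(\overline X,A)\to H^d(F,A)\to\varinjlim_Z H^{d+1}_Z(\overline X,A)\to
H^{d+1}(\overline X,A).$$
Fix $e\geq1$ killing the torsion of the last group. By M1, the cycle class of
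$e\xi_Z$ is the boundary of some $\alpha\in H^d(F,A)$. This defines a homomorphism
$$\theta:M(X)\to H^d(F,A)/{\rm im}\,H^d(\overline X,A),\qquad\theta(\xi)=[\alpha].$$
The residue of $\alpha$ at a point $x$ of codimension one comes from
$H^{d-1}_M(k(x),\Z(d-2))=0$. So $\alpha$ lies in $H^0(\overline X,\cH^d)$.

\subsection{Key Lemma}

\begin{lemma}\label{key}
There are finitely many $A$-linear forms $r_x:H^d(F,A)\to A$ such that $N^d$ kills
every class in $H^d(\overline X,A)_\Q$ on which they all vanish.
\end{lemma}

\begin{proof}
{\it Step 1. Semistable models.} In the Betti setting, after a finite extension of
$K$, the variety $X$ has a semistable model at a place over $v$ \cite{KKMS}. In the
\'etale setting we may replace $K$ by a finite extension of its completion, and
$X$ by an alteration. This is allowed because pull-back is injective on rational
cohomology, respects $N$ up to a non-zero scalar, and is compatible with
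restriction to the generic point. So by \cite[6.5]{dJ} we may assume in both
settings that $X$ has a projective, strictly semistable model $\cX$.

Let $\Sigma$ be the finite set of geometric points of the special fibre which lie
on $d+1$ components. At $x\in\Sigma$ choose local parameters $z_0,\dots,z_d$ whose
product is a uniformizer $\varpi$ of the base.

{\it Step 2. Nearby cycles.} Let $\Lambda$ be $\Z$, respectively $\Z/\ell^\nu$.
Inertia acts trivially on the sheaves $R^q\Psi\Lambda$. The sheaf $R^d\Psi\Lambda$
is supported on $\Sigma$, and its stalk at $x$ is free of rank one, generated by
the cup product of the Kummer classes of $z_1,\dots,z_d$ \cite[\S\S2--3]{Il}.

By the spectral sequence of nearby cycles, the kernel of
\begin{equation}\label{stalks}
H^d(\overline X,\Lambda)\to\bigoplus_{x\in\Sigma}(R^d\Psi\Lambda)_x
=\bigoplus_{x\in\Sigma}\Lambda
\end{equation}
has a filtration with $d$ quotients, on each of which inertia acts trivially. So
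this kernel is killed by $(\sigma-1)^d$ for every $\sigma$ in inertia. It remains
to factor each component of (\ref{stalks}) through $H^d(F,\Lambda)$, compatibly in
$\nu$.

{\it Step 3. The Betti setting.} Choose a ray $\arg\varpi={\rm const}$ which
contains no $k_1$-point, and join it to the base point by a path in $B^*$. Choose
positive reals $a_0,\dots,a_d$, linearly independent over $\Q$, with sum $1$. For
$\varpi$ on the ray, the torus
$$T_\varpi=\{\,z_0\cdots z_d=\varpi,\ \ |z_j|=|\varpi|^{a_j}\mbox{ for all }j\,\}$$
generates the $d$-th homology of the Milnor fibre at $x$.

Let $X'\subset X$ be a non-empty open set. Near $x$, the closure of $X-X'$ in $\cX$
lies in the zero set of a non-zero holomorphic germ $f=\sum f_\mu z^\mu$. By the
choice of the $a_j$, exactly one of its monomials minimizes $\sum a_j\mu_j$, and
this monomial dominates the sum of the others on $T_\varpi$ as $\varpi\to0$. Hence
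$T_\varpi\subset X'_\varpi$ for small $\varpi$.

Parallel transport along the ray and the path gives a class in
$H_d(X'(\C),\Z)$. These classes are compatible as $X'$ shrinks. Evaluation on them
is the required form $r_x$.

{\it Step 4. The \'etale setting.} Let $R$ be the strict henselization of $\cX$ at
$x$. The stalk in (\ref{stalks}) is $H^d$ of the geometric generic fibre of
${\rm Spec}\,R$. Let $F_x$ be the function field of that fibre; it contains $F$.

The parameters $z_0,\dots,z_d$ define a valuation $w$ of ${\rm Frac}\,R$, with
lexicographic value group $\Z^{d+1}$ and separably closed residue field. Extend $w$
to $F_x$. The extension $F_x/{\rm Frac}\,R$ is obtained by adjoining the roots of
$\varpi$ of order prime to the residue characteristic $p$, followed (if $p>0$) by a
tower of extensions of degree $p$. So the new value group $\Gamma$ satisfies
$$\Gamma/\ell^\nu=(\Z^{d+1}+\Q\,w(\varpi))/\ell^\nu,$$
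which is free over $\Lambda$ on $w(z_1),\dots,w(z_d)$.

The Galois cohomology of the henselization $F_x^h$ is the exterior algebra on
$\Gamma/\ell^\nu$. Hence $H^d(F_x^h,\Lambda)$ is free on the cup product of
$z_1,\dots,z_d$, and the stalk maps isomorphically onto it. The maps
$H^d(F,\Lambda)\to H^d(F_x^h,\Lambda)=\Lambda$ give $r_x$ in the limit over $\nu$.
\end{proof}

\subsection{Proof of the Linking Theorem}

Let $\cR$ be the $A$-module of linear forms on $H^d(F,A)$ generated by the forms
$r_x\circ g$, for $g\in G_K$. Let $\cR_0\subset\cR$ consist of those which vanish
on $H^d(\overline X,A)$. For $r\in\cR_0$ define
$$\lk_r(\xi)=r(\theta(\xi))\in A.$$

Let $H_0\subset H^d(\overline X,A)_\Q$ be the common kernel of $\cR$. It is stable
under $G_K$, and it is killed by $N^d$ by Lemma~\ref{key}. So $\pi(H_0)$ spans a
subrepresentation of $V$ killed by $N^d$. Since $V$ is irreducible and $N^d\neq0$
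on $V$, we get $\pi(H_0)=0$.

Suppose that $\lk_r(\xi)=0$ for all $r\in\cR_0$, and let $\alpha$ represent
$\theta(\xi)$. Then $r\mapsto r(\alpha)$ is a linear form on $(\cR/\cR_0)_\Q$. This
is a subspace of the dual of the finite-dimensional space $H^d(\overline X,A)_\Q$.
So, after subtracting from $\alpha$ a class coming from $H^d(\overline X,A)_\Q$, we
may assume that $r(\alpha)=0$ for all $r\in\cR$.

As $\cR$ is stable under $G_K$, we then have $r(g\alpha-\alpha)=0$ for all $r$ and
$g$. So the cocycle (\ref{cocycle}) takes values in the image of $H_0$. The kernel
of $H^d(\overline X,A)_\Q\to I$ is contained in $H_0$, hence $\pi c(e\xi)=0$. This
proves the first assertion.

In the Betti setting $\overline K$ is countable, and hence so is $M(X)$. Its image
$P$ in $\prod_{r\in\cR_0}\Z$ is therefore free, by Specker's theorem
\cite[19.2]{Fu}. So $M(X)\to P$ splits. The bound on the rank follows because
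$\pi c$ factors through $P$. \qed

\begin{schol}\label{complex}
In the Betti setting, $CH^{d-1}(X_\C,d-3)$ and $K_{d-3}(X_\C)$ also have free
direct summands whose rank is at least the dimension of the span of
$\pi c(M(X))$.
\end{schol}

\begin{proof}
By Lemma~\ref{change}(ii), the first group surjects onto $P$. By M3, the second
maps onto a subgroup of $P$ of the same rank, and this subgroup is again free.
\end{proof}

\section{Hypergeometric classes}

\begin{teor}[Non-divisibility]\label{hyper}
Let $m\geq1$.
\begin{enumerate}
\item[(i)] There is a smooth projective complex variety $X$ of dimension $m+3$
such that $CH^{m+2}(X,m)$ and $K_m(X)$ have $\Z$ as a direct summand.
\item[(ii)] Let $k_0$ be $\overline\Q$ or $\overline{\F_p(t)}$, and let $\ell$ be
invertible in $k_0$. There is a smooth projective variety $X$ of dimension $m+3$
over $k_0$ such that $CH^{m+2}(X,m)$ and $K_m(X)$ have non-zero homomorphisms to
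$\Z_\ell$.
\end{enumerate}
\end{teor}

Throughout this section $d=m+3$.

\subsection{The family}

Put $h=4$, except in characteristic $2$, where $h=3$. Work over $\Q(\mu_4)$ or
$\overline\F_p$. Let $\psi$ be a faithful character of $\mu_h$. Put $\psi'=\psi^{-1}$
if $h=4$, and $\psi'=\psi$ if $h=3$. In both cases
$$\psi'^2=\psi^2\notin\{1,\psi,\psi'\}.$$
Consider the smooth projective curves
$$E:\ y^h=x(1-x),\qquad C:\ y^h=1-x,$$
with $\mu_h$ acting on $y$. The curve $E$ has genus one, and $H^1(E)$ is the sum of
the characters $\psi$ and $\psi^{-1}$. The curve $C$ is the $y$-line.

Let $C_0=\dots=C_3=E$ and $C_4=\dots=C_d=C$. Write $x_j$ for the function $x$ on
$C_j$, and put $C_j^\circ=C_j-x_j^{-1}\{0,\infty\}$. Define
$$W=C_0^\circ\times\dots\times C_d^\circ,\qquad\phi=x_0\cdots x_d:W\to\Gm,\qquad
Y_t=\phi^{-1}(t).$$
The map $\phi$ is smooth over $U$, because $x_j:C_j^\circ\to\Gm$ is \'etale away
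from $1$. For $t\in U$, the fibre $Y_t$ is a $\mu_h^{d+1}$-cover of a torus, and the
inertia groups of the divisors $x_j=1$ generate $\mu_h^{d+1}$. So $Y_t$ is
geometrically irreducible, of dimension $d$.

Let $\chi=(\psi,\psi',\psi,\psi',\psi^2,\dots,\psi^2)$, a character of $\mu_h^{d+1}$.
The $\chi_j$-part of $x_{j*}\Ql$ is the sheaf $\cK_j$ of \S\ref{katz}, with
$\beta=\psi^2$ and $(\alpha_j)=(\psi,\psi',\psi,\psi',1,\dots,1)$. Hence
\begin{equation}\label{sheaf}
(R\phi_*\Ql)^\chi=\cV[-d].
\end{equation}
Here $\cV$ is geometrically irreducible of rank $d+1$, with a single Jordan block
at $\infty$.

\subsection{The class}

Choose $z\in CH^1(E\times E)_\Q$ whose cohomology class has a non-zero
$(\psi,\psi')$-component. For $h=4$ take the diagonal. For $h=3$ the curve $E$ is
supersingular, so divisors span $H^2(E\times E)$, and such a $z$ exists.

Let $J\subset\mu_h$ be the stabilizer of the points of $E$ over $x=\infty$. It has
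order $2$ or $3$, and $\psi,\psi'$ are non-trivial on it. Let $\varepsilon$ be the
operator of averaging over $J$. We replace $z$ by
$((1-\varepsilon)\times(1-\varepsilon))z$, which does not change the
$(\psi,\psi')$-component.

Let $\zeta$ generate $\mu_h$, and put $u=(y-1)/(y-\zeta)$. This is a unit on
$C^\circ$, with value $1$ at the point $x=\infty$. Its residues show that its class
in $H^1(C^\circ)$ has a non-zero $\psi^2$-component. Define
$$\Xi=z\times z\times u\times\dots\times u\ \in\ H^{d+1}_M(W,\Q(d-1)),$$
with $m$ factors $u$.

By the K\"unneth formula, the $\chi$-part of the geometric cohomology class of
$\Xi$ is non-zero. By (\ref{sheaf}) it lies in $H^1(\Gm,\cV)$. This group injects
into $H^1(U,\cV)$, since $\cV$ is a direct image from $U$. So $\Xi$ defines a class
$$c_U\in H^1(U,\cV(d-1))$$
which is non-zero geometrically.

The fibre $Y_t$ is affine of dimension $d$, so $c(\Xi|_{Y_t})$ is defined. Its
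$\chi$-part is the pull-back $c_t$ of $c_U$ to the point $t$.

\begin{lemma}\label{choice}
In each of the following cases there is a point $t\in U(K)$ such that $\cV_t$ is
irreducible under $G_L$ for all finite $L/K$, the operator $N^d$ is non-zero on
$\cV_t$, and $c_t\neq0$:
\begin{enumerate}
\item[(a)] the Betti setting, with $K=\overline\Q(t)$ and $v=\infty$;
\item[(b)] the \'etale setting, with $K=\overline\F_p(t)$ and $v=\infty$;
\item[(c)] the \'etale setting, with $K=\Q(\mu_4)$ and a suitable $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) take the generic point. Then $G_K$ surjects onto $\pi_1(U)$. So
$\cV_t$ is irreducible under $G_K$, we have $c_t\neq0$, and $N$ has one Jordan
block, of size $d+1$.

In (c), let $\rho$ be the representation of $\pi_1(U_K)$ on the non-split extension
of the trivial representation by $\cV(d-1)$ defined by $c_U$. For $t$ outside a thin
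set, $G_K$ has the same image under $\rho$ as $\pi_1(U_K)$ \cite[\S10.6]{Se}. For
such $t$, the representation $\cV_t$ is irreducible and $c_t\neq0$.

Choose a prime $p$ not dividing $2\ell D$, and a place $v$ over $p$. A thin set
contains $a/p$ only for a set of integers $a$ of density zero. So we may take
$t=a/p$ with $p\nmid a$. Then $1/t$ is a uniformizer at $v$. By Abhyankar's lemma,
inertia at $v$ acts through the local monodromy of $\cV$ at $\infty$, and maps onto
it. So again $N$ has one Jordan block, of size $d+1$.

In all cases, $\cV_t$ is semisimple under any normal subgroup of finite index of
$G_K$, and the summands are stable under $N$. As there is only one Jordan block,
$\cV_t$ stays irreducible under such a subgroup, and hence under every $G_L$.
\end{proof}

\subsection{Extension to a compactification}

\begin{prop}\label{extend}
Let $t\in U(K)$ and let $L$ be a finite extension of $K$. Let $X$ be smooth and
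projective over $L$, and let $q:X\to\prod C_j$ be an alteration of the closure of
$Y_t$. Put $X^\circ=q^{-1}(Y_t)$. Then the class $q^*\Xi$ on $X^\circ$ extends to a
class $\xi\in H^{d+1}_M(X,\Q(d-1))$.
\end{prop}

\begin{proof}
We use the triangulated categories of rational motives over a base, with their six
operations and localization triangles \cite{CD}.

On $C$, consider the inclusions
$$C^\circ\stackrel{b}{\longrightarrow}C-x^{-1}(0)\stackrel{a}{\longrightarrow}C,$$
and put $\cG_C=a_*b_!\Q$. This object vanishes at $x=\infty$ and restricts to $\Q$ on
$C^\circ$. Since $u=1$ at $x=\infty$, the class of $u$ lifts to a morphism
$\Q\to\cG_C(1)[1]$.

On $E\times E$, let $\cG_E$ be the extension by zero of $\Q$ from the complement of
$$D_\infty=\{x_0=\infty\}\cup\{x_1=\infty\}.$$
The first of these two closed sets is fixed pointwise by $J\times1$, and the second
by $1\times J$. By Mayer--Vietoris, the projector
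$(1-\varepsilon)\times(1-\varepsilon)$ kills the motivic cohomology of $D_\infty$.
So $z$ lifts to a morphism $\Q\to\cG_E(1)[2]$.

Pull these morphisms back to $X$, along the $m$ projections to $C$ and the two
projections to $E\times E$, and take their tensor product. We get
$$\Q_X\to\cG(d-1)[d+1],$$
where $\cG$ restricts to $\Q$ on $X^\circ$ and to zero on each closed set
$\{x_j=\infty\}$.

These closed sets cover $X-X^\circ$. Indeed, at a point where all the $x_j$ are
finite, the relation $x_0\cdots x_d=t$ shows that none of them is zero. So $\cG$ is
the extension by zero of $\Q$ from $X^\circ$, and it has a canonical map to $\Q_X$.
The composite $\Q_X\to\Q_X(d-1)[d+1]$ is the required class $\xi$.
\end{proof}

\subsection{Proof of the Non-divisibility Theorem}

Take $K$, $v$ and $t$ as in Lemma~\ref{choice}. By \cite{dJ} there is an $X$ as in
Proposition~\ref{extend}, geometrically connected over a finite extension $L$ of
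$K$. Let $\xi$ be the class given by that proposition; after multiplying by an
integer we may assume that it is integral.

The map $q:X^\circ\to Y_t$ is proper and generically finite, between smooth
varieties. So we have an equivariant map
$$\pi:H^d(\overline X,\Ql)\to H^d(\overline{X^\circ},\Ql)
\stackrel{q_*}{\longrightarrow}H^d(\overline{Y_t},\Ql)\to\cV_t.$$
Since $q_*q^*=\deg q$, the class $\pi c(\xi)$ is a non-zero multiple of $c_t$. So it
is non-zero.

Apply Theorem~\ref{link} over $L$, with $V=\cV_t(d-1)$. In case (a),
Scholium~\ref{complex} gives (i). In cases (b) and (c) we get a homomorphism
$\lk_r:M(X)\to\Z_\ell$ with $\lk_r(\xi)\neq0$. Together with M3, this gives (ii).
\qed

\section{The range of divisibility}

\begin{teor}[Range]\label{range}
Let $k$ be an algebraically closed field which is not algebraic over a finite
field, and let $\ell$ be a prime invertible in $k$.
\begin{enumerate}
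\item[(i)] Let $i\neq2n$. There is a smooth projective $d$-fold $X$ over $k$ with
$H^i_M(X,\Z(n))\otimes\QZ\neq0$ if and only if $n+2\leq i<2n$ and $n<d$.
\item[(ii)] Let $m\geq1$. There is a smooth projective $d$-fold $X$ over $k$ with
$K_m(X)\otimes\QZ\neq0$ if and only if $d\geq m+3$.
\end{enumerate}
\end{teor}

\begin{proof}
The necessity of the inequalities is known (cf.\ \cite{CTS}); we recall the
argument. For $i>2n$ the group $H^i_M(X,\Z(n))$ is zero. If $i\leq n+1$ or $n\geq d$,
then by M2 the group $H^i_M(X,\Z(n))\otimes\QZ$ injects into
$H^i_{\acute et}(X,\QZ(n))$. This injection factors through
$H^i(X,\Z_\ell(n))\otimes\QZ$, and so it is zero by M1.

For $i=2n-m$, the inequalities in (i) force $d\geq m+3$. So if $d\leq m+2$, all the
groups $CH^n(X,m)\otimes\QZ$ vanish. Then $K_m(X)\otimes\QZ=0$ by M4.

Conversely, assume the inequalities in (i). Put $m=2n-i\geq1$ and $a=i-n-2\geq0$.
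The field $k$ contains $\overline\Q$ or $\overline{\F_p(t)}$. By
Theorem~\ref{hyper}(ii) and Lemma~\ref{change}(i), there is a smooth projective
$X'$ over $k$, of dimension $m+3$, such that $CH^{m+2}(X',m)\otimes\QZ$ and
$K_m(X')\otimes\QZ$ are non-zero.

We have $n=m+2+a$, and hence $d-m-3\geq a$. Put $X=X'\times\PP^{d-m-3}$. By the
projective bundle formula, $CH^{m+2}(X',m)$ is a direct summand of
$CH^n(X,m)=H^i_M(X,\Z(n))$. This proves (i). For any $d\geq m+3$, the group $K_m(X')$
is a direct summand of $K_m(X'\times\PP^{d-m-3})$, which proves (ii).
\end{proof}

\section{Products of K3 surfaces}

For $s\neq0,1$, let $S_s$ be the minimal elliptic surface over the $\tau$-line with
equation
$$y^2=\tau(\tau-s)\,x(x-1)(x-\tau).$$
It is a quadratic twist of the Legendre surface. Its singular fibres have types
$I_2^*,I_2,I_0^*,I_2^*$, at $\tau=0,1,s,\infty$. So it is a K3 surface, and the fibre
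components and the zero section span a lattice of rank $19$.

\begin{teor}[Infinite rank]\label{k3}
Let $s,s'\in\C$ be algebraically independent over $\Q$, and put
$X=S_s\times S_{s'}$. Then $H^2(X,\cK_3)=CH^3(X,1)$ and $K_1(X)$ have free direct
summands of infinite rank. In particular, they are infinite modulo every prime.
\end{teor}

\subsection{Monodromy}\label{mono}

Let $T_s\subset H^2(S_s,\Q)$ be the orthogonal complement of the above lattice. It
has rank $3$. Put $x_0=x$, $x_1=\tau/x$ and $x_2=s/\tau$. Then $S_s$ is birational to
the double cover
$$\eta^2=-(1-x_0)(1-x_1)(1-x_2)$$
of the torus $x_0x_1x_2=s$.

Apply \S\ref{katz} with all $\alpha_j$ trivial and $\beta$ quadratic. It shows that
$H^2_c$ of this cover contains an absolutely irreducible local system of rank $3$,
with $N^2\neq0$ at $s=\infty$. The irreducible constituents of the cohomology of a
family of curves have $N^2=0$. So this local system also occurs in $H^2(S_s)$, and
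it must be $T$. It remains irreducible on subgroups of finite index, as in
Lemma~\ref{choice}.

Consequently the period map is not constant, and $T_s$ is the transcendental part
of $H^2(S_s,\Q)$ when $s$ is transcendental. The elliptic involution $\iota$ acts on
$T_s$ by $-1$, since it does so on the $2$-form.

Choose $c_1\in\C$ transcendental over $\Q(s,s')$, and put $c_2=s'-c_1s$. We use the
Betti setting with
$$k_1=\overline{\Q(c_1,c_2)},\qquad K=k_1(s),\qquad v=\infty.$$
Thus the base is the generic line $s'=c_1s+c_2$ in the $(s,s')$-plane.

On this line the four points $s=0,1$ and $s'=0,1$ are distinct. So $G_K$ surjects
onto $\pi_1(U)\times\pi_1(U)$. Hence $T_s\otimes T_{s'}$ is an absolutely irreducible
direct summand of $H^4(\overline X,\Q)$, and $N^4\neq0$ on it. Let $\pi$ be the
projection onto this summand. By Scholium~\ref{complex}, it suffices to show that
$\pi c(M(X))$ spans a space of infinite dimension.

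\subsection{A higher cycle and its boundary}

Let $Z\subset S_s\times S_{s'}$ be the closure of the surface $\{\tau=\tau',\ x=x'\}$.
The function $w=(\tau-s)y'/y$ on $Z$ satisfies $w^2=(\tau-s)(\tau-s')$. Put
$$\mu=\frac{s+s'}2,\qquad f=\frac{\tau-\mu+w}{\tau-\mu-w}.$$
The numerator and denominator of $f$ are integral over the polynomial ring in
$\tau$, and
\begin{equation}\label{norm}
(\tau-\mu+w)(\tau-\mu-w)=(s-s')^2/4.
\end{equation}
So ${\rm div}f$ is a $1$-cycle on the product $\Phi\times\Phi'$ of the two fibres
over $\tau=\infty$.

These fibres have type $I_2^*$. Their components are rational, and each is
preserved by $\iota$, because the component group is $(\Z/2)^2$. Hence
$\iota\times1$ acts trivially on $CH_1(\Phi\times\Phi')$. On the other hand,
$\iota\times1$ preserves $Z$ and sends $f$ to $1/f$. So $2\,{\rm div}f$ is rationally
equivalent to zero on $\Phi\times\Phi'$.

Therefore there are functions $g_a$ on the components $Z_a$ of $\Phi\times\Phi'$ such
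that
$$\xi(s,s')=(Z,f^2)+\sum_a(Z_a,g_a)$$
has zero divisor. It defines a class in $CH^3(S_s\times S_{s'},1)$. The construction
applies to any pair of distinct parameters.

\begin{lemma}\label{boundary}
Let $\sigma\neq\sigma'$ be elements of $\overline K$. Consider a place of
$\overline K$ over $k_1$ at which both take the same value $b'\neq0,1,\infty$. Then the
$T_\sigma\otimes T_{\sigma'}$-component of $c(\xi(\sigma,\sigma'))$ has non-zero
restriction to the local monodromy group at this place.
\end{lemma}

\begin{proof}
The product $S_\sigma\times S_{\sigma'}$ has good reduction $S_{b'}\times S_{b'}$. The
cycle map commutes with localization. So the value of the cocycle on a small loop
is, up to sign, the class of the boundary
$$\partial\xi\in CH^2(S_{b'}\times S_{b'}).$$
This boundary is the sum of the divisors of $f^2$ and of the $g_a$, computed on the
closures of $Z$ and of the $Z_a$ in the smooth model.

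Exactly two components of the special fibre of these closures dominate the
$\tau$-line: the diagonal $\Delta$ and the graph $\Gamma_\iota$. The closure of $Z$ is
smooth over the base at their generic points. All other components lie in a product
of two fibres. So they are products of curves, and have no $T\otimes T$-component.

On $\Delta$ we have $w=\tau-b'$, so the numerator of $f$ is a unit there. By
(\ref{norm}), $f$ has order $-2\,{\rm ord}(\sigma-\sigma')$ along $\Delta$.
Symmetrically, it has the opposite order along $\Gamma_\iota$. So the
$T\otimes T$-component of $\partial\xi$ is that of
$$-4\,{\rm ord}(\sigma-\sigma')\,(\Delta-\Gamma_\iota).$$
As $\iota=-1$ on $T$, this is a non-zero multiple of the identity of $T$.
\end{proof}

\subsection{Proof of the Infinite Rank Theorem}

The period map is open, and the orbits of $SO(T_s)$, a group over $\Q$, are dense in
the period domain. So there are infinitely many $s_j\in\C-\{0,1\}$ with a rational
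Hodge isometry $T_{s_j}\cong T_s$. By Mukai's theorem for K3 surfaces of Picard
number at least $11$ \cite{Mu}, a multiple of each isometry is induced by an
algebraic correspondence $\Gamma_j$.

Consider the parameters $\sigma$ for which some algebraic correspondence induces an
isomorphism $T_\sigma\cong T_s$. This set is countable, because the period map is not
constant, and it is stable under ${\rm Aut}(\C/\Q(s))$. So each $s_j$ is algebraic
over $\Q(s)$. By symmetry, $s$ is algebraic over $\Q(s_j)$. We may take $\Gamma_j$ to
be defined over $\overline{\Q(s)}$. Put
$$\xi_j=(\Gamma_j\times{\rm id})_*\,\xi(s_j,s')\in M(X).$$

Let $D_j$ be the plane curve over $\overline\Q$ with generic point $(s,s_j)$. It is
neither horizontal nor vertical. Each curve occurs for only finitely many $j$, so we
may assume that the $D_j$ are distinct.

The generic line meets $D_j$ in a point $(b_j,b_j')$. Since the line contains no
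$\overline\Q$-point, this is a generic point of $D_j$. So $b_j$ and $b_j'$ are
transcendental, and the $b_j\in k_1$ are pairwise distinct.

There is a place of $\overline K$ over $s=b_j$ at which $s_j$ takes the value $b_j'$.
At this place $s'$ also takes the value $b_j'$. The correspondence $\Gamma_j$ induces
an isomorphism on $T$, equivariant for a subgroup of finite index. So by
Lemma~\ref{boundary}, the class $\pi c(\xi_j)$ is non-zero on a local monodromy group
over $b_j$.

Each class $\pi c(\xi)$ comes from the fundamental group of a Zariski open subset of
a finite cover of the line. So it vanishes on all local monodromy groups outside
finitely many points of the line. The same then holds uniformly on any
finite-dimensional span of such classes. Since the $b_j$ are distinct, the classes
$\pi c(\xi_j)$ span a space of infinite dimension. \qed

\medskip
Taking products with projective spaces gives, for all $3\leq n<d$, a smooth
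projective complex $d$-fold $X$ for which $CH^n(X,1)$ has a free direct summand of
infinite rank. By Theorem~\ref{range}, this range of $n$ and $d$ cannot be enlarged.

\appendix
\section{Comments}

\subsection{Finite fields}

The question of Colliot-Th\'el\`ene and Schreieder includes finite fields and their
algebraic closures. There Parshin's conjecture predicts that the groups in
(\ref{star}) are torsion even before tensoring. These fields carry no non-trivial
valuation, so Lemma~\ref{key} gives nothing, and this case remains open.

\subsection{Infinite rank in higher degrees}

For $m\geq2$ we obtain a summand $\Z$ in $CH^{m+2}(X,m)$, but not a summand of
infinite rank. So the problem noted in \cite{AZ} is solved here only for $m=1$. The
proof of Theorem~\ref{k3} uses cycles which acquire a boundary at smooth fibres. For
$m\geq2$ such a boundary lies in $CH^{m+1}(-,m-1)$ of a smooth projective variety.
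Its cohomology class is then torsion by M1, so that argument does not extend.

\end{document}
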